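\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\En}{\mathcal E}
\newcommand{\e}{\varepsilon}
\newcommand{\f}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[A short proof of the Nazarov--Tolsa--Volberg theorem]
{An energy identity for the Riesz transform and a short proof of the Nazarov--Tolsa--Volberg theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nazarov, Tolsa and Volberg proved that if the $d$-dimensional Riesz transform is bounded in $L^2(\mu)$ for an Ahlfors--David regular measure $\mu$ in $\R^{d+1}$, then the non-BAUP cells of $\mu$ form a Carleson family, so that $\mu$ is uniformly rectifiable. We give a short, elementary and self-contained proof with a polynomial bound for the Carleson constant. It rests on an exact identity that expresses $\int|R\nu|^2\,d\nu$ as a weighted integral of the squared Taylor remainder of the Newtonian potential of $\nu$.
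\end{abstract}

\maketitle

\section{Introduction}

\subsection*{The theorem}
Throughout, $d\ge1$ is an integer, $n=d+1$, measures are positive Borel measures in $\R^n$, and balls are open. Put
\[
K(x)=\frac{x}{|x|^{n}},\qquad K_\e(x)=\frac{x}{\max(\e,|x|)^{n}},\qquad
R\nu=K*\nu,\qquad R_\e\nu=K_\e*\nu .
\]
A measure $\mu$ with support $E$ is \emph{AD regular} if, for some $C_0\geq 1$,
\begin{align}
\mu(B(x,r))&\le C_0r^d &&(x\in\R^n,\ r>0),\label{upper}\\
\mu(B(x,r))&\ge C_0^{-1}r^d &&(x\in E,\ 0<r\le\diam E).\label{lower}
\end{align}
Its Riesz transform is \emph{bounded in $L^2(\mu)$} if, for some $M$,
\begin{equation}\label{bounded}
\|R_\e(f\mu)\|_{L^2(\mu)}\le M\|f\|_{L^2(\mu)}\qquad(f\in L^2(\mu),\ \e>0).
\end{equation}
(One may take $K_\e=K\chi_{\{|x|>\e\}}$ instead; the proof is unchanged.)

Let $\D=\bigcup_k\D_k$ be a David--Semmes lattice of $\mu$, normalized as in \cite{NTV}, and put $\ell(Q)=16^{-k}$ for $Q\in\D_k$. We use only that the cells of each generation $\D_k$ are pairwise disjoint and that
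\begin{equation}\label{cells}
B\bigl(z_Q,\tfrac18\ell(Q)\bigr)\subset Q\subset B\bigl(z_Q,4\ell(Q)\bigr)
\quad\text{for some }z_Q\in E .
\end{equation}
In \cite{NTV} the set $E$ is unbounded. If $E$ is bounded, we keep, as usual, only the cells with $\ell(Q)\le\diam E$.

A cell $Q$ is \emph{$\delta$-non-BAUP} if there is a point $x_Q\in Q\cap E$ such that every hyperplane through $x_Q$ contains a point $y\in B(x_Q,\ell(Q))$ with $B(y,\delta\ell(Q))\cap E=\varnothing$. There are no such cells when $\delta\ge1$.

\begin{theorem}\label{main}
Let $\mu$ satisfy \eqref{upper}, \eqref{lower} and \eqref{bounded}. Then for every $\delta\in(0,1)$ the $\delta$-non-BAUP cells form a Carleson family. More precisely, for every $P\in\D$,
\[
\sum_{\substack{Q\subset P\\ Q\text{ is $\delta$-non-BAUP}}}\mu(Q)
\le C(d,C_0)\,(1+M^2)\,\delta^{-2d-3}\,\mu(P).
\]
\end{theorem}

Apart from the explicit constant, this is the main theorem of Nazarov, Tolsa and Volberg \cite{NTV}. By a criterion of David and Semmes \cite{DS2}, its conclusion implies that $\mu$ is uniformly rectifiable.

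\subsection*{Earlier work}
For $d=1$, uniform rectifiability was proved by Mattila, Melnikov and Verdera \cite{MMV}. They used the identity of \cite{Me,MV} between the $L^2$ norm of the Cauchy transform and Menger curvature. Jaye and Nazarov \cite{JN} later gave a proof for $d=1$ by reflectionless measures. Farag \cite{F} showed that the pointwise positivity behind the curvature identity fails for $d\ge2$.

The proof for all $d$ in \cite{NTV} takes 85 pages. It finds flat cells by tangent measures and a flattening lemma, arranges flat and non-BAUP cells in alternating layers, and proves an almost orthogonality estimate for these layers. It then bounds the contribution of each layer from below by means of a reflection, an extremal problem and a maximum principle, following \cite{ENV}.

D\k{a}browski and Tolsa \cite{DT} proved, by a longer argument, a stronger result on $\beta$-numbers that does not need \eqref{lower}; see also the survey \cite{T}. A recent preprint of OpenAI \cite{O} treats AD regular measures of higher codimension. It also finds flat cells by tangent measures, and then propagates flatness to smaller scales by two further compactness arguments and a Liouville theorem for a fractional equation.

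\subsection*{What is new}
Let $\sigma$ be the area of the unit sphere $S\subset\R^n$. Put $\Phi(x)=\log|x|$ if $n=2$ and $\Phi(x)=|x|^{2-n}/(2-n)$ if $n\ge3$. Let $\nu$ be a compactly supported measure satisfying \eqref{upper}, and let $u=\Phi*\nu$ be its potential. The function $u$ is continuous, since by \eqref{upper} the integral $\int_{B(x,s)}|\Phi(x-y)|\,d\nu(y)$ tends to $0$ with $s$, uniformly in $x$. In the sense of distributions,
\[
\nabla u=R\nu\in L^1_{\rm loc}(\R^n),\qquad \Delta u=\sigma\nu .
\]
Define the Taylor remainder and the energy
\begin{gather*}
w(x,z)=u(x)-u(z)-\nabla u(z)\cdot(x-z),\\
\En(\nu)=\int\!\!\int_{\R^n}\frac{w(x,z)^2}{|x-z|^{n+2}}\,dz\,d\nu(x).
\end{gather*}
The function $w(x,\cdot)$ measures the failure of $u-u(x)$ to be homogeneous of degree one about $x$. It vanishes in the flat model case $u(z)=|z_n|$, $x_n=0$.

\begin{theorem}\label{identity}
If $\nu$ has a density in $C_c^\infty(\R^n)$, then
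\[
\En(\nu)=\frac{\sigma}{n}\int|R\nu|^2\,d\nu .
\]
\end{theorem}

To my knowledge this identity is new. It plays the role that the curvature identity plays in the plane: every location and scale contributes a nonnegative amount to $\En$, so there is no interaction between scales to control. To prove Theorem~\ref{main} it remains to see that each non-BAUP cell contributes a definite amount, and one test function shows this.

The complete proof occupies Sections \ref{s:id}--\ref{s:sum}. It uses no blow-up or compactness argument, stopping time, extremal problem, maximum principle or Calder\'on--Zygmund theory, and it quotes nothing beyond textbook real analysis. Section~\ref{s:beta}, which is not needed for Theorem~\ref{main}, derives from the same identity a version of the main inequality of \cite{DT}.

Several ingredients have precedents. The first half of the proof of Theorem~\ref{identity} is the classical Rellich--Pohozaev computation in logarithmic polar coordinates, which also underlies Weiss's monotonicity formula \cite{W}. The new point is to integrate it against $\nu$ in the centre $x$, which removes the term without a sign by antisymmetry. Deducing flatness from the defect in a monotonicity formula is in the spirit of Naber and Valtorta \cite{NV}. Step~1 of Lemma~\ref{hole} is a standard device from \cite{DS1}.

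Below, $C_d$ denotes constants depending only on $d$, and $c,C$ denote positive constants depending only on $d$ and $C_0$.

\section{The identity}\label{s:id}

\begin{proof}[Proof of Theorem~\ref{identity}]
Here $u$ is smooth, and $\nabla u(z)\to0$ and $u(z)/|z|\to0$ as $|z|\to\infty$. Fix $x$. Write $z=x+r\theta$ with $r=e^t$ and $\theta\in S$, and define $f$ by
\[
u(z)=u(x)+r f(t,\theta).
\]
The radial component of $\nabla u(z)$ is $f+f_t$, and its tangential component is $\nabla_\theta f$. Hence, using $\Delta=\partial_r^2+\frac{n-1}r\partial_r+r^{-2}\Delta_\theta$,
\[
w(x,z)=rf_t,\qquad r\Delta u(z)=f_{tt}+nf_t+(n-1)f+\Delta_\theta f .
\]
Multiply the second equation by $f_t$ and integrate by parts on $S$. This gives
\begin{equation}\label{ode}
\int_S w\,\Delta u\,d\theta=n\int_S\frac{w^2}{r^2}\,d\theta+H'(t),
\end{equation}
where
\[
H(t)=\frac12\int_S\bigl(f_t^2+(n-1)f^2-|\nabla_\theta f|^2\bigr)\,d\theta .
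\]
As $t\to+\infty$, the functions $f$, $f_t$ and $\nabla_\theta f$ tend to $0$ uniformly, so $H(t)\to0$. As $t\to-\infty$, with $p=\nabla u(x)$, we have uniformly
\[
f\to p\cdot\theta,\qquad f_t\to0,\qquad|\nabla_\theta f|^2\to|p|^2-(p\cdot\theta)^2,
\]
so $H(t)\to\frac12\int_S\bigl(n(p\cdot\theta)^2-|p|^2\bigr)\,d\theta=0$.

Integrate \eqref{ode} over $t\in\R$. Since $d\theta\,dt=|x-z|^{-n}dz$ and $\Delta u=\sigma\nu$, we obtain
\begin{align*}
\frac n\sigma\int\frac{w(x,z)^2}{|x-z|^{n+2}}\,dz
&=\int\frac{w(x,z)}{|x-z|^{n}}\,d\nu(z)\\
&=\int\left[\frac{u(x)-u(z)}{|x-z|^n}+\nabla u(z)\cdot K(z-x)\right]d\nu(z).
\end{align*}
Now integrate against $d\nu(x)$. Both terms in the bracket are $O(|x-z|^{1-n})$, so they are integrable with respect to $\nu\times\nu$. The first is antisymmetric in $(x,z)$ and contributes $0$. The second contributes $\int\nabla u\cdot R\nu\,d\nu=\int|R\nu|^2\,d\nu$.
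\end{proof}

We pass to singular measures by mollification.

\begin{corollary}\label{energy}
If $\nu$ is compactly supported and satisfies \eqref{upper}, then
\[
\En(\nu)\le C_d\Bigl(\liminf_{\e\to0}\|R_\e\nu\|_{L^2(\nu)}^2+C_0^2\,\nu(\R^n)\Bigr).
\]
\end{corollary}

\begin{proof}
Fix $0\le\rho\in C_c^\infty(B(0,1))$ with $\int\rho=1$. Put $\rho_\e=\e^{-n}\rho(\cdot/\e)$ and $\nu_\e=\rho_\e*\nu$, so that
\[
\int F\,d\nu_\e=\iint F(x+\e h)\,\rho(h)\,dh\,d\nu(x).
\]
For $|h|\le1$ and $v\in\R^n$,
\[
|(K*\rho_\e)(v+\e h)-K_\e(v)|\le\frac{C_d\,\e}{(\e+|v|)^{d+1}} .
\]
Indeed, if $|v|\le4\e$, both terms are $O(\e^{-d})$. If $|v|>4\e$, the second term is $K(v)$ and the first is an average of $K$ over $B(v,2\e)$, where $|\nabla K|\le C_d|v|^{-d-1}$.

Summing over dyadic annuli and using \eqref{upper}, we get $|R\nu_\e(x+\e h)-R_\e\nu(x)|\le C_dC_0$ for all $x$. Let $w_\e$ be the Taylor remainder of the potential $u_\e=\rho_\e*u$ of $\nu_\e$. Theorem~\ref{identity} for $\nu_\e$ gives
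\[
\iiint\frac{w_\e(x+\e h,z)^2}{|x+\e h-z|^{n+2}}\,dz\,\rho(h)\,dh\,d\nu(x)
\le C_d\bigl(\|R_\e\nu\|_{L^2(\nu)}^2+C_0^2\,\nu(\R^n)\bigr).
\]
As $\e\to0$, we have $u_\e\to u$ locally uniformly and $\nabla u_\e(z)\to\nabla u(z)$ at every Lebesgue point $z$ of $\nabla u$. For such $z$, therefore, $w_\e(x+\e h,z)\to w(x,z)$ for all $x$ and $h$. Fatou's lemma finishes the proof.
\end{proof}

\section{A hole costs energy}\label{s:hole}

Let $\nu$ be as in Corollary~\ref{energy}. For fixed $x$, the product rule gives, in the sense of distributions,
\[
\Delta_zw(x,z)=\Delta u+(z-x)\cdot\nabla\Delta u=\sigma\bigl(\nu+(z-x)\cdot\nabla\nu\bigr).
\]
Thus, for $\f\in C_c^\infty(\R^n)$,
\begin{equation}\label{affine}
\begin{split}
A_\f(x)&:=\int\bigl[(n-1)\f(z)+(z-x)\cdot\nabla\f(z)\bigr]\,d\nu(z)\\
&\phantom{:}=-\frac1\sigma\int w(x,z)\,\Delta\f(z)\,dz .
\end{split}
\end{equation}
The first expression shows that $A_\f$ is an \emph{affine} function of $x$. The second allows us to bound it by the local energy
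\[
e(a,r)=\frac1{r^{n+2}}\int_{B(a,r)}\int_{B(a,r)}w(x,z)^2\,dz\,d\nu(x).
\]

\begin{lemma}\label{hole}
Let $\mu$ satisfy \eqref{upper} and \eqref{lower}. Let $a\in E$, $0<r\le\diam E$ and $0<\delta<1$, and let $\nu$ be the restriction of $\mu$ to a ball containing $B(a,4r)$. Suppose that every hyperplane through $a$ contains a point $y\in B(a,r)$ with $B(y,\delta r)\cap E=\varnothing$. Then
\[
e(a,4r)\ge c\,\delta^{2d+3}r^d .
\]
\end{lemma}

\begin{proof}
Replacing $\nu$ by $r^{-d}\nu(a+r\,\cdot)$ replaces $u$ by $r^{-1}u(a+r\,\cdot)$ plus a constant, and the new value of $e(0,4)$ is $r^{-d}e(a,4r)$. So, rescaling $\mu$ in the same way, we may assume that $a=0$ and $r=1$.

\smallskip
\emph{Step 1: a hyperplane spanned by points of $E$.}
Let $V$ be a linear subspace of dimension at most $d-1$, and let $0<\tau<1$. The points of $B(0,1)$ within distance $\tau$ of $V$ can be covered by $C_d\tau^{1-d}$ balls of radius $\tau$. By \eqref{upper}, they have measure at most $C_dC_0\tau$. Fix $\tau=\tau(d,C_0)$ so that this is less than $C_0^{-1}\le\mu(B(0,1))$. Starting with $x_0=0$, we can then choose successively $x_1,\dots,x_d\in E\cap B(0,1)$ with
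\[
\dist\bigl(x_j,\operatorname{span}(x_0,\dots,x_{j-1})\bigr)\ge\tau .
\]
These points span a hyperplane through $0$. By hypothesis it contains a point $y$ with $|y|<1$ and $B(y,\delta)\cap E=\varnothing$.

The parallelepiped with edges $x_1,\dots,x_d$ has $d$-dimensional volume at least $\tau^d$. By Cramer's rule, $y=\sum_{j=1}^d\lambda_jx_j$ with $|\lambda_j|\le\tau^{-d}$. Every affine function $A$ satisfies $A(y)=A(x_0)+\sum_{j=1}^d\lambda_j(A(x_j)-A(x_0))$, and hence
\begin{equation}\label{interp}
|A(y)|\le C\max_{0\le j\le d}|A(x_j)| .
\end{equation}

\smallskip
\emph{Step 2: a test function centred in the hole.}
Fix a smooth nonincreasing function $\eta$ on $\R$ with $\eta'=-1$ on $[0,2]$ and $\eta=0$ on $[3,\infty)$. Fix a smooth function $\kappa$ with $\kappa=0$ on $[0,\frac12]$ and $\kappa=1$ on $[1,\infty)$. Put
\[
\f(z)=s^{-d}\,\eta(s)\,\kappa(s/\delta),\qquad s=|z-y| .
\]
Then $\f\in C_c^\infty(B(0,4))$. It vanishes for $s\le\delta/2$, and $|\nabla^k\f|\le Cs^{-d-k}$ for $k=1,2$. Using polar coordinates for the first bound below, and \eqref{upper} on dyadic annuli for the second, we get
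\begin{equation}\label{norms}
\int|\Delta\f|^2\,dz\le C\delta^{-d-3},\qquad
|\nabla A_\f|\le\int|\nabla\f|\,d\nu\le C\delta^{-1}.
\end{equation}
For $z\in E$ we have $s\ge\delta$. Since $n-1=d$, it follows that
\[
(n-1)\f(z)+(z-y)\cdot\nabla\f(z)=s^{1-d}\eta'(s)\qquad(z\in E).
\]
The right side is nonpositive. It is at most $-2^{1-d}$ on $E\cap B(0,1)$, where $s<2$. Therefore
\[
|A_\f(y)|\ge2^{1-d}\mu(B(0,1))\ge c .
\]

\smallskip
\emph{Step 3: conclusion.}
By \eqref{interp}, $|A_\f(x_j)|\ge c$ for some $j$. By \eqref{norms}, $|A_\f|\ge c/2$ on a ball $B(x_j,c'\delta)\subset B(0,2)$, where $c'=c'(d,C_0)\in(0,1)$. Now \eqref{lower}, \eqref{affine}, the Cauchy--Schwarz inequality and \eqref{norms} give
\[
c\,\delta^d\le\int_{B(0,4)}A_\f^2\,d\nu
\le C\Bigl(\int|\Delta\f|^2\,dz\Bigr)e(0,4)
\le C\delta^{-d-3}e(0,4).\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:sum}

Fix $P\in\D$, and let $\mathcal F$ be the family of $\delta$-non-BAUP cells contained in $P$. For $Q\in\mathcal F$ put $B_Q=B(x_Q,4\ell(Q))$. By \eqref{cells}, the inclusion $Q\subset P$ forces $\ell(Q)\le32\ell(P)$, so all these balls lie in $B=B(z_P,200\ell(P))$.

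Let $\nu=\chi_B\mu$. By Corollary~\ref{energy} and by \eqref{bounded} with $f=\chi_B$,
\begin{equation}\label{total}
\En(\nu)\le C(1+M^2)\mu(B)\le C(1+M^2)\mu(P).
\end{equation}
By Lemma~\ref{hole}, every $Q\in\mathcal F$ satisfies
\[
\mu(Q)\le C\ell(Q)^d\le C\delta^{-2d-3}e(x_Q,4\ell(Q)).
\]
Summing, we get
\[
\sum_{Q\in\mathcal F}\mu(Q)\le C\delta^{-2d-3}\iint w(x,z)^2
\Biggl(\sum_{Q\in\mathcal F:\ x,z\in B_Q}\ell(Q)^{-n-2}\Biggr)dz\,d\nu(x).
\]
Only cells with $\ell(Q)>|x-z|/8$ occur in the inner sum. Each generation contributes at most $C_d$ cells, because their balls $B(z_Q,\frac18\ell(Q))$ are disjoint and lie in $B(x,9\ell(Q))$. So the inner sum is at most $C_d|x-z|^{-n-2}$, and
\[
\sum_{Q\in\mathcal F}\mu(Q)\le C\delta^{-2d-3}\En(\nu).
\]
Together with \eqref{total}, this proves Theorem~\ref{main}.\qed

\section{A complement: \texorpdfstring{$\beta$}{beta}-numbers of general measures}\label{s:beta}

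The energy also controls the Jones square function, with no lower bound on the measure. Put
\[
\Theta_\nu(a,r)=\frac{\nu(B(a,r))}{r^d},\qquad
\beta_\nu(a,r)^2=\inf_L\frac1{r^{d+2}}\int_{B(a,r)}\dist(x,L)^2\,d\nu(x),
\]
where $L$ ranges over affine hyperplanes.

\begin{proposition}\label{beta}
If $\nu$ is compactly supported and satisfies \eqref{upper}, then
\[
\int\!\!\int_0^\infty\beta_\nu(a,r)^2\,\Theta_\nu(a,r)\,\frac{dr}r\,d\nu(a)\le C_d\,\En(\nu).
\]
\end{proposition}

\begin{proof}
Put $G(x,r)=r^{-n-2}\int_{B(x,3r)}w(x,z)^2\,dz$. By Fubini's theorem,
\[
\int\!\!\int_0^\infty G(x,r)\,\frac{dr}r\,d\nu(x)=\frac{3^{n+2}}{n+2}\,\En(\nu).
\]
Let $B=B(a,r)$ be a ball with $\nu(B)>0$. Take $\psi\in C_c^\infty(B(a,2r))$ with $\psi\ge\chi_B$ and $|\nabla\psi|\le C_d/r$, and define
\[
A_j(x)=\int w(x,z)\,\partial_j\psi(z)\,dz,\qquad j=1,\dots,n .
\]
Since $\int\partial_j\psi\,dz=0$, the term $u(x)$ drops out. Hence each $A_j$ is affine, and
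\[
\sum_{j=1}^n\partial_jA_j=-\int\nabla u\cdot\nabla\psi\,dz=\sigma\int\psi\,d\nu\ge\sigma\nu(B).
\]
Choose $j$ with $|\nabla A_j|\ge\sigma\nu(B)/n$, and let $L=\{A_j=0\}$. For $x\in B$, the Cauchy--Schwarz inequality gives
\[
\nu(B)^2\dist(x,L)^2\le C_dA_j(x)^2\le C_d\,r^{2d+2}G(x,r).
\]
Consequently
\[
\beta_\nu(a,r)^2\,\Theta_\nu(a,r)\le\frac{C_d}{\nu(B(a,r))}\int_{B(a,r)}G(x,r)\,d\nu(x).
\]
Integrate against $d\nu(a)\,dr/r$ and use Fubini's theorem. It remains to note that
\[
\int_{B(x,r)}\frac{d\nu(a)}{\nu(B(a,r))}\le C_d .
\]
Indeed, $B(x,r)$ is covered by $C_d$ balls $B'$ of radius $r/2$. Each contributes at most $1$, because $B'\subset B(a,r)$ for $a\in B'$.
\end{proof}

Proposition~\ref{beta} and Corollary~\ref{energy} together give the main inequality of D\k{a}browski and Tolsa \cite{DT} for compactly supported measures, with $\liminf_{\e\to0}\|R_\e\nu\|_{L^2(\nu)}$ in place of the norm of the principal value.

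In particular, let $\mu$ be as in Theorem~\ref{main}, and let $b\in E$ and $0<r_0\le\diam E$. Taking $\nu=\chi_{B(b,2r_0)}\mu$ and using \eqref{lower}, we get
\[
\int_{B(b,r_0)}\int_0^{r_0}\beta_\mu(a,r)^2\,\frac{dr}r\,d\mu(a)\le C(1+M^2)\,r_0^d .
\]
David and Semmes \cite{DS1} proved that an AD regular measure is uniformly rectifiable if and only if the left side is at most a constant times $r_0^d$ for all such $b$ and $r_0$. This gives a second route from \eqref{bounded} to uniform rectifiability, which does not use the BAUP criterion of \cite{DS2}.

\end{document}
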